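\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\AA{{\mathbb A}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\sR{{\mathsf R}}
\def\sM{{\mathsf M}}
\def\nf{{\rm nf}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\CH}{CH}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{The Tautological Rings of Hurwitz Spaces}
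\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every degree $d$, the tautological ring of the Hurwitz space of smooth genus $g$ covers of degree $d$ of the projective line, in a range of codimensions that grows linearly with $g$. All relations come from identities between the power sums $\sum\lambda_i^{1-k}$ of the partitions of $d$. In this range the tautological ring is the pure cohomology of the locus of covers that do not factor. Its graded dimensions do not depend on $g$, but already for $d=4$ its isomorphism class does.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cH_{d,g}$ be the stack of covers of degree $d\geq 3$ of a smooth rational curve by a smooth connected projective curve of genus $g\geq 2$, with arbitrary ramification. It carries a universal cover $\gamma:\cC\to\PP$, where $p:\PP\to\cH_{d,g}$ is a $\PP^1$-fibration. Write $K$ and $\theta$ for the first Chern classes of the relative dualizing sheaves of $\cC$ and $\PP$ over $\cH_{d,g}$, and put $h=-\theta/2$. The rational Chow ring of $\PP$ is free over that of $\cH_{d,g}$ with basis $1,h$. We can thus write
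$$
h^2=c,\qquad s_k:=\gamma_*(K^k)=u_k+\kappa_{k-1}h\quad (k\geq 1), \eqno(1)
$$
with classes $c$ and $u_k$ of codimension $2$ and $k$ on $\cH_{d,g}$, and with the usual kappa classes. These classes generate the \emph{tautological ring} $R^*(\cH_{d,g})$.

This is the ring in which calculations of cycle classes on Hurwitz spaces take place. It contains the classes of the ramification loci studied by Kazarian and Lando \cite{KL} and the Chern classes of the Tschirnhausen bundle. It also contains the class of the Maroni divisor, whose extensions to the boundary were calculated by van der Geer and Kouvidakis \cite{GK}. Canning and Larson \cite{CL1} put forward two questions about it: which classes are tautological, and what is the structure of the ring? The trigonal case was treated by Patel and Vakil \cite{PV} and completed in \cite{CL2}. For $d=4$ and $d=5$ the ring was determined in \cite{CL2} up to codimension about $g/d$. These results rest on the explicit parametrizations of covers of degree at most $5$. For larger $d$ it is shown in \cite{CL1} that $\dim R^i(\cH_{d,g})$ is bounded independently of $g$.

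On the topological side, Zheng \cite{Zh} found the stable cohomology ring for $d=3$, and Landesman and Levy \cite{LL1,LL2} calculated the stable homology of Hurwitz spaces with prescribed ramification. Bianchi \cite{Bi2} recently determined the stable rational cohomology of $\cH_{d,g}$ as a vector space. He asks in \cite[Remark 1.8]{Bi2} for the ring structure, and whether it stabilizes too.

In this paper we determine the tautological ring for all $d$ in a stable range. To a partition $\lambda$ of $d$ we associate the substitution
$$
s_k\longmapsto \theta^k\sum_i\lambda_i^{1-k}. \eqno(2)
$$
A polynomial in $\theta$ and the $s_k$ that vanishes under all these substitutions turns out to vanish in the Chow ring of $\PP$ (Thm.\ \ref{relations}). By (1) it gives two relations on $\cH_{d,g}$. Our main result (Thm.\ \ref{main}) says that for $g\geq C_d(i+1)$, with $C_d$ depending only on $d$, \emph{there are no other relations in codimension $i$}. It also says that in this range the cycle class map is an isomorphism
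$$
R^i(\cH_{d,g})\ \cong\ W_{2i}H^{2i}(\cH^{\nf}_{d,g}),
$$
where $\cH^{\nf}_{d,g}$ is the open substack of covers that do not factor through an intermediate curve. So every algebraic cycle of small codimension on $\cH^{\nf}_{d,g}$ is homologous to a unique tautological class. For $d$ prime and $g>(d-1)^2$ this is a statement about the locus of curves of gonality $d$ in $\mathcal M_g$.

We draw three consequences. Modulo nilpotents the stable tautological ring is the polynomial ring on $\kappa_1,\dots,\kappa_{\lfloor d/2\rfloor-1}$ (Cor.\ \ref{nil}). For composite $d$ and large $g$ the covers that factor give non-tautological classes of bounded codimension (Thm.\ \ref{factor}); for $d=4$ this was left open in \cite{CL1}. Finally, the cohomology rings of the spaces $\cH_{4,g}$, truncated in degree $8$, are pairwise non-isomorphic for large $g$ (Thm.\ \ref{unstable}). Thus the ring structure does not stabilize.

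The proof has three steps. We first derive the relations from the fact that a fibre cannot have more than $d$ points. The idea of using empty ramification loci occurs in \cite{PV}, and our Chern class formulas are of the kind considered in \cite{KL}. Next we bound the size of the ring defined by these relations. We do this by comparing it with a ring built from the graded class algebra of $S_d$, by means of a cumulant expansion with the approximate factorization property of \cite{Sn}. In the last step we show that the pure cohomology attains this bound and is spanned by explicit tautological cycles. The topological input here is the theorem of Landesman and Levy. The role of the graded class algebra in the topology of Hurwitz spaces was found by Bianchi \cite{Bi1}, see also \cite{DP}. Our resolution in Section \ref{model} is a form of the factorization homology of a commutative algebra, cf.\ \cite{Ho}.

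We do not determine the cycles homologous to zero, nor the products of cohomology classes that are not pure, and we do not make $C_d$ explicit. We work over $\CC$, and all Chow and cohomology groups have rational coefficients. We often write $\cH$ for $\cH_{d,g}$. Throughout, $b=2g-2+2d$ and $(n)_k=n(n-1)\cdots(n-k+1)$.

\section{Relations from Partitions}

Let $\Lambda=\QQ[\theta,s_0,s_1,\dots]$, graded by $\deg\theta=1$ and $\deg s_k=k$. For a partition $\lambda$ of any size let $\ev_\lambda:\Lambda\to\QQ[\theta]$ be the substitution (2). It is what localization at the origin gives for the union of the maps $z\mapsto z^{\lambda_i}$. A polynomial killed by all $\ev_\lambda$ is zero. Indeed, for $\theta=1$ the values of $(s_0,\dots,s_r)$ include the semigroup generated by the $r+1$ independent vectors $(n^{1-k})_{0\le k\le r}$ with $1\le n\le r+1$. We put
$$
\Lambda_d=\Lambda/(s_0-d),\qquad I_d=\bigcap_{\lambda\vdash d}\ker(\ev_\lambda)\subset\Lambda_d,\qquad A_d=\Lambda_d/I_d .
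$$

A \emph{profile} is a possibly empty multiset $\mu=(m_1,\dots,m_\ell)$ of integers $m_a\geq 2$. It records the ramification in a fibre, or the non-trivial cycles of a permutation. We write $\ell(\mu)=\ell$ and $|\mu|=\sum m_a$, and we call $w(\mu)=|\mu|-\ell$ the \emph{order} of $\mu$. The group $\Aut\mu$ permutes the equal parts.

Consider the fibre product $\PP\times\cC^\ell$ over $\cH$, with points $(y,x_1,\dots,x_\ell)$. Let $D_a$ be the divisor $\gamma(x_a)=y$, let $\Delta_{aa'}$ be the diagonal $x_a=x_{a'}$, and let $K_a$ be the pullback of $K$ under $x_a$. We need the two products
$$
\prod_{a=1}^{\ell}\ \prod_{j=0}^{m_a-1}\Big(D_a+jK_a-\sum_{a'<a}m_{a'}\Delta_{aa'}\Big), \eqno(3)
$$
$$
\prod_{a=1}^{\ell}D_a\prod_{j=1}^{m_a-1}\Big(jK_a-\theta-\sum_{a'<a}(m_{a'}-1)\Delta_{aa'}\Big). \eqno(4)
$$
Expand them into monomials. The diagonals in a monomial form a graph, whose components give a set partition of $\{1,\dots,\ell\}$. Suppose that a block $G$ carries $r$ factors $D_a$, $k$ factors $K_a$ and $|G|-1+t$ diagonals. Then $r\geq1$, as one sees from the least element of $G$. Since $D_a^2=-\theta D_a$ and $\Delta_{aa'}^2=-K_a\Delta_{aa'}$, this block contributes the factor
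$$
(-1)^t(-\theta)^{r-1}s_{k+t} \eqno(5)
$$
to the direct image of the monomial on $\PP$. Applying this rule to (3) and (4) we obtain polynomials $\Phi_\mu$ and $\Psi_\mu$ in $\Lambda$, homogeneous of degree $w(\mu)$. For example, $B:=\Phi_{(2)}=s_1-s_0\theta$ is the class of the branch divisor.

\begin{lemma}\label{eval}
For every partition $\lambda$ we have
$$
\ev_\lambda\Phi_\mu=\sum_\iota\prod_i(\lambda_i)_{|\mu^i|}\Big(\frac{-\theta}{\lambda_i}\Big)^{w(\mu^i)},
$$
$$
\ev_\lambda\Psi_\mu=\sum_\iota\prod_i\lambda_i^{\ell(\mu^i)}(\lambda_i-1)_{w(\mu^i)}\Big(\frac{-\theta}{\lambda_i}\Big)^{w(\mu^i)} .
$$
Here $\iota$ runs over the maps from $\{1,\dots,\ell\}$ to the index set of $\lambda$, and $\mu^i$ consists of the $m_a$ with $\iota(a)=i$. In particular $\Phi_\mu$ and $\Psi_\mu$ do not depend on the ordering of the parts.
\end{lemma}

\begin{proof}
Given $\iota$, substitute $D_a=-\theta$ and $K_a=\theta/\lambda_{\iota(a)}$. Substitute $\Delta_{aa'}=-K_a$ if $\iota(a)=\iota(a')$, and $\Delta_{aa'}=0$ otherwise. Then divide by $\prod(-K_a)$ and sum over $\iota$. For a monomial only the maps $\iota$ that are constant on its blocks contribute, and a block gives
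$$
(-1)^t(-\theta)^{r-1}\theta^{k+t}\sum_i\lambda_i^{1-k-t},
$$
which is the value of $\ev_\lambda$ on (5). Applied to the unexpanded products (3) and (4) the same procedure gives the two formulas.
\end{proof}

Modulo $\theta$ only the blocks with $r=1$ survive in $\Phi_\mu$, and such a block gives a multiple of $s_k$ with $k=\sum_{a\in G}(m_a-1)\geq1$. Hence
$$
\Phi_\mu\equiv\prod_a(m_a-1)!\,s_{m_a-1}+(\text{products of fewer factors }s_k)\pmod\theta . \eqno(6)
$$
For $\mu$ non-empty, the coefficient of $s_{w(\mu)}$ in $\Phi_\mu$ is
$$
(-1)^{\ell(\mu)-1}(|\mu|-1)!\neq 0. \eqno(7)
$$
To see this take $\lambda=(n)$ and $\theta=nK$ in Lemma \ref{eval}, so that $s_k$ becomes $nK^k$, and compare the terms linear in $n$.

\begin{proposition}\label{basis}
The $\Phi_\mu$ form a basis of $\Lambda_d$ over $\QQ[\theta]$, and those with $|\mu|>d$ form a basis of $I_d$. Thus $A_d$ is a finite free $\QQ[\theta]$-module, and $A_d[\theta^{-1}]=\prod_{\lambda\vdash d}\QQ[\theta^{\pm1}]$.
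\end{proposition}

\begin{proof}
The first statement follows from (6). By Lemma \ref{eval} the value $\ev_\lambda\Phi_\mu$ is $(-\theta)^{w(\mu)}$ times a sum of non-negative numbers. This sum is positive precisely when $|\mu^i|\leq\lambda_i$ for all $i$ and some $\iota$. For $\lambda\vdash d$ that is impossible if $|\mu|>d$. If $|\mu|\leq d$ it means that $\mu$, completed by parts $1$ to a partition of $d$, refines $\lambda$. So the matrix $(\ev_\lambda\Phi_\mu)$ with $\lambda\vdash d$ and $|\mu|\leq d$ is square and triangular with non-zero diagonal.
\end{proof}

\begin{theorem}\label{relations}
For all $g$, every element of $I_d$ vanishes in $\CH^*(\PP)$.
\end{theorem}

\begin{proof}
The product (3) is the top Chern class of the bundle on $\PP\times\cC^\ell$ with fibre
$$
H^0\big(C,\ \mathcal O(\gamma^*y)/\mathcal O(\gamma^*y-\textstyle\sum m_ax_a)\big).
$$
The canonical section of $\mathcal O(\gamma^*y)$ induces a section of this bundle, which vanishes exactly where $\gamma^*y\geq\sum m_ax_a$. If $|\mu|>d$ it vanishes nowhere, so $\Phi_\mu=0$ on $\PP$. Now use Proposition \ref{basis}.
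\end{proof}

To pass from $\PP$ to $\cH$ we use Weil restriction.

\begin{definition}\label{defR}
For a commutative $\QQ[\theta]$-algebra $A$ let $\Res(A)$ be the $\QQ[c]$-algebra generated by symbols $a^{(0)},a^{(1)}$ for $a\in A$, subject to the relations which say that
$$
A\to\Res(A)[h]/(h^2-c),\qquad a\mapsto a^{(0)}+a^{(1)}h,
$$
is a homomorphism of $\QQ$-algebras sending $\theta$ to $-2h$. If $A$ is graded we put $\deg a^{(\epsilon)}=\deg a-\epsilon$ and $\deg c=2$. For a $\QQ$-algebra $Z$ we write $\Res(Z)$ for $\Res(Z[\theta])$. Finally we set
$$
\sR_{d,g}=\Res(A_d)/\big(s_1^{(1)}-(2g-2)\big).
$$
\end{definition}

Concretely, $\sR_{d,g}$ is the quotient of $\QQ[c,u_1,u_2,\dots,\kappa_1,\kappa_2,\dots]$ by the coefficients of $1$ and $h$ in the $\Phi_\mu$ with $|\mu|>d$, after the substitution (1) with $\kappa_0=2g-2$. In this ring $B^{(1)}=b$. By Theorem \ref{relations} we have for all $g$ a surjection
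$$
\sR_{d,g}\longrightarrow R^*(\cH_{d,g}). \eqno(8)
$$

\section{The Class Algebra of the Symmetric Group}

The purpose of this section is to bound the dimension of $\sR^i_{d,g}$.

Call a factorization $\sigma=\sigma_1\cdots\sigma_r$ of permutations \emph{minimal} if the orders of the profiles of the $\sigma_j$ add up to that of $\sigma$. In that case all $\sigma_j$ preserve the cycles of $\sigma$, so a minimal factorization of $\sigma$ is the same as a minimal factorization of each of its cycles. The graded class algebra $Z$ of Farahat and Higman \cite{FH} has a basis $z_\mu$ indexed by the profiles and is graded by order. The coefficient of $z_\nu$ in $z_{\mu^1}\cdots z_{\mu^r}$ is the number of minimal factorizations of a fixed permutation of profile $\nu$ into factors of profiles $\mu^1,\dots,\mu^r$. The $z_\mu$ with $|\mu|>d$ span an ideal. The quotient $Z_d$ is the associated graded of the centre of $\QQ[S_d]$; by \cite{LS} it is also the cohomology ring of the Hilbert scheme of $d$ points in the plane. We write $z_m$ for $z_{(m)}$ and $\xi=z_2$.

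We use the formula of Goulden and Jackson \cite{GJ}. If $\sum w(\mu^j)=n-1$ and all $|\mu^j|\leq n$, then the number of factorizations of an $n$-cycle into factors of profiles $\mu^1,\dots,\mu^r$ is
$$
n^{r-1}\prod_{j=1}^r\frac{(n-1-w(\mu^j))!}{(n-|\mu^j|)!\,|\Aut\mu^j|}. \eqno(9)
$$
Define a linear map $\varphi:Z\to\Lambda$ by $\varphi(z_\mu)=\Phi_\mu/|\Aut\mu|$.

\begin{lemma}\label{phi}
We have $\varphi(z_{m_1}\cdots z_{m_\ell})=\Psi_{(m_1,\dots,m_\ell)}$. The algebra $Z$ is the polynomial ring on the $z_m$, and for homogeneous $a\in Z$ we have
$$
\varphi(\xi a)=(B+w(a)\theta)\,\varphi(a). \eqno(10)
$$
\end{lemma}

\begin{proof}
We check the first identity after applying $\ev_\lambda$. The map
$$
z_\nu\longmapsto\sum z_{\nu^1}\otimes z_{\nu^2}\otimes\cdots,
$$
with the sum over all ways of writing $\nu$ as a union of profiles $\nu^i$, one for each part of $\lambda$, is a ring homomorphism. This holds because minimal factorizations are made cycle by cycle. By Lemma \ref{eval}, $\ev_\lambda\circ\varphi$ is the composite of this map with $\bigotimes_i(\ev_{(\lambda_i)}\circ\varphi)$. In view of the formula for $\ev_\lambda\Psi_\mu$ we may therefore assume $\lambda=(n)$. Write $z_{m_1}\cdots z_{m_\ell}=\sum a_\nu z_\nu$ and $w=\sum(m_a-1)$. We have to show
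$$
\sum_\nu a_\nu\frac{(n)_{|\nu|}}{|\Aut\nu|}=n^\ell(n-1)_w .
$$
If $w\geq n$ both sides vanish. Otherwise we count the factorizations of an $n$-cycle into cycles of lengths $m_1,\dots,m_\ell$ followed by $n-1-w$ transpositions. By (9) there are $n^{\ell+n-2-w}$ of them. If we first multiply the $\ell$ cycles and then apply (9), we find
$$
n^{n-1-w}\sum_{|\nu|\leq n}a_\nu\frac{(n-1-w)!}{(n-|\nu|)!\,|\Aut\nu|}.
$$
Equating the two counts gives the identity.

Modulo $\theta$ we have $\Psi_\mu\equiv\prod(m_a-1)!\,s_{m_a-1}$. So the monomials in the $z_m$ are independent, and by counting they form a basis of $Z$. It suffices to prove (10) for such a monomial. Appending a part $2$ to $\mu$ multiplies the term of $\ev_\lambda\Psi_\mu$ indexed by $\iota$ by
$$
-\theta\sum_i\big(\lambda_i-1-w(\mu^i)\big)=\ev_\lambda B+w(\mu)\theta. \qedhere
$$
\end{proof}

From now on we let $\varphi$ take values in $\Lambda_d$. By Proposition \ref{basis} it maps the kernel of $Z\to Z_d$ into $I_d$. It is not multiplicative, and we measure its failure by symmetric multilinear brackets $\langle a_1,\dots,a_n\rangle\in\Lambda_d[\theta^{-1}]$. They are defined recursively by
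$$
\varphi(a_1\cdots a_n)=\sum_\pi\prod_{G\in\pi}(-\theta)^{|G|-1}\langle a_G\rangle, \eqno(11)
$$
where $\pi$ runs over the set partitions of $\{1,\dots,n\}$ and $a_G=(a_j)_{j\in G}$. For homogeneous arguments the bracket has degree $\sum w(a_j)-n+1$.

\begin{lemma}\label{brackets}
All brackets lie in $\Lambda_d$. If $a_1$ maps to zero in $Z_d$, then $\langle a_1,\dots,a_n\rangle\in I_d$.
\end{lemma}

\begin{proof}
Group the monomials of (4) according to their set partition. A block $G$ carries exactly $|G|$ factors $D_a$, and its total contribution depends only on the $m_a$ with $a\in G$. By (5) this contribution is divisible by $\theta^{|G|-1}$. Together with Lemma \ref{phi} this proves the first claim when all arguments are generators $z_m$. The general case follows by induction from $\langle 1\rangle=1$, from $\langle 1,a_2,\dots,a_n\rangle=0$ for $n\geq2$, and from
$$
\langle aa',a_2,\dots,a_n\rangle=-\theta\langle a,a',a_2,\dots,a_n\rangle+\sum_{G\sqcup G'=\{2,\dots,n\}}\langle a,a_G\rangle\langle a',a_{G'}\rangle .
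$$
This last identity is obtained by expanding $\varphi(aa'a_2\cdots a_n)$ in two ways.

Inverting (11) writes $\theta^{n-1}\langle a_1,\dots,a_n\rangle$ as a linear combination of products, each having a factor $\varphi(a_1a)$ with $a\in Z$. If $a_1$ maps to zero in $Z_d$ this factor lies in $I_d$. Since $A_d$ has no $\theta$-torsion, the second claim follows.
\end{proof}

Besides its degree, the ring $\Res(Z_d)$ has a grading by order, in which $a^{(0)}$ and $a^{(1)}$ have order $w(a)$ and $c$ has order $0$. Let $\Res(Z_d)^i_w$ be the part of degree $i$ and order $w$.

\begin{proposition}\label{bound}
If $b\geq 2i$, there is a linear surjection $\Res(Z_d)^i_b\to\sR^i_{d,g}$.
\end{proposition}

\begin{proof}
The rings $\Res(Z)$ and $\Res(\Lambda_d)$ are polynomial rings over $\QQ[c]$, on the $z_m^{(\epsilon)}$ and on the $s_k^{(\epsilon)}$ with $k\geq1$ respectively. Adjoin to both a square root $h$ of $c$ and invert it. Put $a_\pm=a^{(0)}\pm ha^{(1)}$. The maps $a\mapsto a_\pm$ are ring homomorphisms, we have $\theta_\pm=\mp2h$, and
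$$
a^{(\epsilon)}=\tfrac12\sum_\pm(\pm h)^{-\epsilon}a_\pm .
$$
The ring $\Res(Z)[h^{\pm1}]$ is $\QQ[h^{\pm1}]\otimes Z\otimes Z$ via $a\otimes a'\mapsto a_+a'_-$. So we can define a $\QQ[h^{\pm1}]$-linear map $\Omega$ to $\Res(\Lambda_d)[h^{\pm1}]$ by
$$
\Omega(a_+a'_-)=\varphi(a)_+\,\varphi(a')_- .
$$
Insert (11), and write $\epsilon_G=\sum_{j\in G}\epsilon_j$. We get
$$
\begin{aligned}
\Omega\big(a_1^{(\epsilon_1)}\cdots a_n^{(\epsilon_n)}\big)
&=\sum_\pi\prod_{G\in\pi}\tfrac12\sum_\pm(\pm h)^{|G|-1-\epsilon_G}\langle a_G\rangle_\pm\\
&=\sum_\pi\prod_{G\in\pi}\big((-\theta/2)^{|G|-\epsilon_G}\langle a_G\rangle\big)^{(1)} .
\end{aligned} \eqno(12)
$$
By Lemma \ref{brackets} the map $\Omega$ therefore sends $\Res(Z)$ to $\Res(\Lambda_d)$, preserving degrees, and it induces a map $\Res(Z_d)\to\Res(A_d)$.

Give $s_k^{(\epsilon)}$ order $k$ and $c$ order $0$. By (12) the image of a monomial $\prod z_{m_j}^{(\epsilon_j)}$ is a non-zero multiple of $\prod s_{m_j-1}^{(\epsilon_j)}$ plus terms of smaller order. Now $\sR^i_{d,g}$ is spanned by monomials not involving $s_1^{(1)}$, and these have order at most $2i$. Hence $\sR^i_{d,g}$ is spanned by the images of the $\Res(Z_d)^i_w$ with $w\leq 2i$.

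Finally, (10) gives
$$
\Omega(\xi^{(1)}a_+a'_-)=\big(B^{(1)}-w(a)-w(a')\big)\,\Omega(a_+a'_-).
$$
Thus for $u$ of order $w$ we have $\Omega(\xi^{(1)}u)=(b-w)\,\Omega(u)$ in $\sR_{d,g}$. The element $\xi^{(1)}$ has degree $0$ and order $1$. So for $w<b$ the image of $\Res(Z_d)^i_w$ is contained in that of $\Res(Z_d)^i_{w+1}$, and the result follows.
\end{proof}

\section{The Cohomology of a Stratum}

We now turn to topology and first consider covers whose profiles are all prescribed. A cover does not factor if and only if its monodromy group is primitive. If there is a simple branch point, this means that the group is $S_d$, and then the cover has no automorphisms. We need a standard connectedness statement.

\begin{lemma}\label{braid}
Fix $\sigma\in S_d$ and a finite list of non-trivial conjugacy classes in which the class of transpositions occurs $n>d^2+d$ times. Assume that the product of their signs is the sign of $\sigma$. Then the tuples with these classes, in any order, that generate $S_d$ and have product $\sigma$ form one non-empty orbit of the braid group.
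\end{lemma}

\begin{proof}
Move the entries that are not transpositions to the front, in a prescribed order, and call them special. Among more than $d(d-1)$ transpositions some $\tau$ occurs three times. We can move two copies to the end, and the other entries still generate $S_d$. A pair $(\tau,\tau)$ passes any entry without change and can be conjugated by any other entry. So it can be replaced by an arbitrary pair $(\tau',\tau')$.

Passing one member of this pair across a special entry conjugates that entry by $\tau'$. We then return both transpositions to the back by moves that keep the special entries. Repeating this, we give the special entries prescribed values. Now we split off $d-1$ pairs and choose them so that they generate $S_d$. We are reduced to tuples of transpositions generating $S_d$, of given length and product. These form one orbit by the theorem of Clebsch in the form of Kluitmann \cite{Kl}, and they exist because $n\geq3(d-1)$.
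\end{proof}

We use the following case of \cite[Theorem 1.4.6]{LL2}. There are constants $I$ and $J$, depending only on $d$, with this property. Take a component of the Hurwitz space of covers of $\AA^1$ with group $S_d$, with the sheets labelled near $\infty$, with $n>Iq+J$ simple branch points and with any given numbers of branch points in the other non-trivial classes. Then its map to the configuration space of points coloured by the conjugacy classes is an isomorphism on $H_q(-,\QQ)$.

Let $P\to S$ be a $\PP^1$-bundle over a smooth variety. A \emph{type} $\tau$ is a multiset of non-empty profiles $\mu$ with $|\mu|\leq d$, of total order $b$. Let $X_\tau\to S$ be the space of configurations of distinct points in a fibre of $P$, labelled by the members of $\tau$. Let $Y_\tau\to X_\tau$ be the space of non-factoring covers with this branching. If $\tau$ contains the profile $(2)$, this map is finite \'etale.

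\begin{proposition}\label{stratum}
There is a constant $C'_d$ such that if $(2)$ occurs at least $C'_d(r+1)$ times in $\tau$, then $Y_\tau\to X_\tau$ is surjective, and the kernel $\cK$ of the trace map from the direct image of $\QQ_{Y_\tau}$ to $\QQ_{X_\tau}$ satisfies
$$
H^k_c(X_\tau,\cK)=0\qquad\text{for }k\geq 2\dim X_\tau-r .
$$
\end{proposition}

\begin{proof}
The local system $\cK$ is self-dual, so we have to show that $H^q(X_\tau,\cK)=0$ for $q\leq r$. By transfer we may pass to the finite \'etale cover of $X_\tau$ on which one simple branch point is marked. This cover is a fibre bundle over $P$, and its fibre $X'$ is a coloured configuration space of $\AA^1$. By the Leray spectral sequence it suffices to treat $X'$.

Over $X'$ the points of $Y_\tau$ are the conjugacy classes of tuples that generate $S_d$ and whose product is a transposition. The tuples whose product is a fixed transposition form a finite cover $Y'$ of $Y_\tau|_{X'}$. It is non-empty and connected by Lemma \ref{braid}. By the theorem just quoted, $H^q(X')\to H^q(Y')$ is an isomorphism for $q\leq r$. This map is the composite of two injections, through $H^q(Y_\tau|_{X'})=H^q(X')\oplus H^q(X',\cK)$. Hence the last summand vanishes.
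\end{proof}

\section{A Model for the Branch Morphism}\label{model}

In this section we put the strata together. We keep track of weights and of explicit cycles, since these are what we need for the tautological ring.

Choose a minimal Tate resolution $(\QQ\langle V\rangle,\partial)\to Z_d$. Thus $\QQ\langle V\rangle$ is the free graded-commutative algebra on a space $V=\bigoplus_{j\geq0}V_j$, graded by homological degree $j$ and by order. The differential preserves the order, $\partial V$ consists of decomposable elements, and the homology is $Z_d$. By Lemma \ref{phi} we may take for $V_0$ the span of some of the $z_m$. By minimality $V_j$ lives in orders $\geq j+1$, and $\xi$ is the only generator of order $1$.

Let $\sM=\Res(\QQ\langle V\rangle)$. It is the free graded-commutative $\QQ[c]$-algebra on elements $v^{(0)},v^{(1)}$, with $v$ in a basis of $V$, and its differential is determined by the condition that $v\mapsto v^{(0)}+v^{(1)}h$ commutes with $\partial$. The generator $v^{(\epsilon)}$ has order $w(v)$ and degree $w(v)-\epsilon$. The part $\sM^m_b$ of degree $m$ and order $b$ is a finite complex in homological degrees $0,\dots,m$, and
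$$
H_0(\sM^m_b)=\Res(Z_d)^m_b .
$$
For every generator other than $\xi^{(1)}$ the order is at most twice the degree. So for $b\geq2m$ multiplication by $\xi^{(1)}$ identifies $\sM^m_b$ with $\sM^m_{b+1}$.

\begin{theorem}\label{cohomology}
There is a constant $C''_d$ such that for $g\geq C''_d(q+1)$ the following hold.
\begin{enumerate}
\item[(i)] The mixed Hodge structure on $H^q(\cH^{\nf}_{d,g})$ is of Tate type, and
$$
\dim\gr^W_{2m}H^q(\cH^{\nf}_{d,g})=\dim H_{2m-q}(\sM^m_b).
$$
This number does not depend on $g$.
\item[(ii)] The subspace $W_qH^q(\cH^{\nf}_{d,g})$ is zero for odd $q$ and is spanned by tautological classes for even $q$.
\item[(iii)] The restriction map $H^q(\cH_{d,g})\to H^q(\cH^{\nf}_{d,g})$ is surjective.
\end{enumerate}
\end{theorem}

The stability of the Betti numbers in (i) is not new, see \cite{Bi2}. The proof occupies the rest of this section.

Let $S$ be the Grassmannian of planes in a vector space of very large dimension, and let $P\to S$ be the projectivized tautological bundle. In the degrees that concern us $H^*(S)=\QQ[c,\eta]$, with $\eta$ the first Chern class. Let $\cH_S$ be the stack of covers of the fibres of $P$. It approximates a $\mathbb G_m$-gerbe over $\cH$, so in these degrees $H^*(\cH_S)=H^*(\cH)[\eta]$. The same holds for $\cH^{\nf}$. Powers of $P$ will be taken over $S$. Put $X=\Sym^b_SP$ and $N=\dim X$. The branch morphism
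$$
\br:\cH_S\to X
$$
is separated and quasi-finite. As we use rational coefficients, the smooth stack $\cH_S$ may be replaced by its coarse space in sheaf-theoretic statements.

We work in the heart of the classical $t$-structure on the derived category of mixed Hodge modules on $X$, see \cite[4.6]{Sa}. This is an abelian category with an exact faithful functor to constructible sheaves. Hence equalities of maps and exactness can be checked on stalks.

\smallskip
\emph{A complex of sheaves.} For homogeneous basis elements $v_1,\dots,v_n$ of $V$ of total order $b$ we have the finite map
$$
\sigma:P^n\to X,\qquad (y_a)\mapsto\sum w(v_a)\,y_a .
$$
Form the sum of the sheaves $\sigma_*\QQ$ over all such sequences of total homological degree $j$. Let $\cF^j$ be its subsheaf of invariants under permutation of the entries, with the Koszul sign rule. Each monomial $v'_1\cdots v'_r$ in $\partial v$ gives a diagonal $P\to P^r$ compatible with the maps to $X$. Restriction along these diagonals defines maps $\cF^j\to\cF^{j+1}$.

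At a divisor $D=\sum n_yy$ the stalk of $\cF^\bullet$ is the dual of the complex $\bigotimes_y\QQ\langle V\rangle_{n_y}$, where the subscript is the order. Therefore $\cF^\bullet$ is a finite resolution of $\cF=\ker(\cF^0\to\cF^1)$, and
$$
\cF_D=\Big(\bigotimes_y(Z_d)_{n_y}\Big)^{\vee}. \eqno(13)
$$

The group $H^k(X,\cF^j)$ is a direct summand of the cohomology of a union of varieties $P^n$. So it is pure of weight $k$ and of Tate type, and the spectral sequence
$$
E_1^{j,k}=H^k(X,\cF^j)\Rightarrow H^{j+k}(X,\cF)
$$
degenerates at $E_2$. The homology of $P$ is free over $H^*(S)$, on the basis $h\cap[P]$, $[P]$ dual to $1,h$. We denote these two classes, on a factor labelled $v$, by $v^{(0)}$ and $v^{(1)}$. The direct image under a diagonal is dual to the multiplication in $H^*(P)=H^*(S)[h]/(h^2-c)$. By the K\"unneth formula the dual of the row $E_1^{\bullet,2N-2m}$ is thus the part of degree $m$ and order $b$ of $\sM[\eta]$. We conclude that
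$$
\big(\gr^W_{2N-2m}H^{2N-q}(X,\cF)\big)^\vee\cong H_{2m-q}\big((\sM[\eta])^m_b\big), \eqno(14)
$$
and that no odd weights occur.

\smallskip
\emph{A trace map.} Let $z_{m_1},\dots,z_{m_n}$ be generators in $V_0$ of total order $b$. Let $T\subset\cC_S^n$ be the locus where the ramification divisor equals $\sum(m_a-1)x_a$. It is the zero locus of the section of a bundle of rank $b$ obtained by restricting $d\gamma$ to this divisor. The map $\rho:T\to\cH_S$ is finite and the map $f:T\to P^n$ given by the $\gamma(x_a)$ is quasi-finite. Hence $T$ is a local complete intersection of the expected dimension, and $f$ is flat. Its class is
$$
[T]=\prod_a\prod_{j=1}^{m_a-1}\Big(jK_a-\gamma(x_a)^*\theta-\sum_{a'<a}(m_{a'}-1)\Delta_{aa'}\Big). \eqno(15)
$$
Since $\br\circ\rho=\sigma\circ f$, pullback under $\rho$ followed by the trace of $f$ gives a map $\br_!\QQ\to\sigma_*\QQ$. Together these maps define $\mathrm{tr}:\br_!\QQ\to\cF^0$.

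We calculate it on stalks. The stalk of $\br_!\QQ$ at $D$ has a basis consisting of the covers $\gamma_0$ with branch divisor $D$. Fix such a cover, with profile $\mu(y)$ over $y$. Its versal deformation space over a fixed target is the product, over the ramification points, of the spaces of polynomials
$$
z^e+a_2z^{e-2}+\cdots+a_e ,
$$
with $e$ the ramification index. This description shows that $f$ is \'etale where the $\gamma(x_a)$ are distinct.

Take $(y_a)\in\sigma^{-1}(D)$ and a nearby tuple $(y'_a)$ of distinct points. The coefficient of $(y_a)$ in $\mathrm{tr}(\gamma_0)$ is $1/|\Aut\gamma_0|$ times the number of deformations with profile $(m_a)$ over $y'_a$ for all $a$. By Riemann's existence theorem, monic centred polynomials of degree $e$ with given critical values and profiles correspond to minimal factorizations of a fixed $e$-cycle with these profiles. They tend to $z^e$ when the critical values tend to $0$. So the number of deformations is the product over $y$ of the coefficients of $z_{\mu(y)}$ in $\prod_{y_a=y}z_{m_a}$. This shows that $\mathrm{tr}$ takes values in $\cF$, and that in terms of (13)
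$$
\mathrm{tr}(\gamma_0)=\frac1{|\Aut\gamma_0|}\bigotimes_y z_{\mu(y)}^\vee . \eqno(16)
$$

\smallskip
\emph{Comparison.} Let $\br^{\nf}$ be the restriction of $\br$ to $\cH^{\nf}_S$, and consider the composite
$$
\br^{\nf}_!\QQ\longrightarrow\br_!\QQ\longrightarrow\cF . \eqno(17)
$$
Fix $r>q$ and stratify $X$ by the multiplicities of the divisor. A divisor in a stratum of codimension $\leq r$ has at least $b-2r$ simple points. Assume $b-2r\geq C'_d(r+1)$. By (13) the restriction of $\cF$ to such a stratum is the direct image of $\QQ$ from the union of the spaces $X_\tau$ lying over it. By (16) the map (17) is there the direct image of the trace maps of $Y_\tau\to X_\tau$. By Proposition \ref{stratum} it is surjective, and its kernel has no compactly supported cohomology in degrees $\geq2N-r$.

On the union of the other strata the compactly supported cohomology of any constructible sheaf vanishes in degrees $>2(N-r-1)$. It follows that (17) induces isomorphisms of mixed Hodge structures
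$$
H^{2N-q'}_c(\cH^{\nf}_S)\cong H^{2N-q'}(X,\cF)\qquad\text{for }q'\leq q . \eqno(18)
$$
Taking $r=q+1$, the assumption holds for $g\geq C''_d(q+1)$ with a suitable constant, which we take so large that also $b\geq2q$.

\begin{proof}[Proof of Theorem \ref{cohomology}]
By (14), (18) and Poincar\'e duality we get the formula in (i) with a polynomial variable $\eta$ adjoined on both sides. We cancel it by comparing generating series. Only $m\leq q$ contributes, so the answer is independent of $g$.

There are no odd weights, which gives (ii) for odd $q$. For even $q$ the spectral sequence shows that $W_qH^q(\cH^{\nf}_S)$ is the image of the dual of $H^{2N-q}(X,\cF^0)$. By the construction of $\mathrm{tr}$ this image is spanned by the restrictions of the classes $\rho_*(f^*\alpha\cap[T])$ with $\alpha\in H^*(P^n)$. Here $\alpha$ is a polynomial in $c$, $\eta$ and the classes $h$ of the factors. By (15) these classes are polynomials in $\eta$ with tautological coefficients. Putting $\eta=0$ gives (ii).

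The isomorphism (18) factors through $H_c^{2N-q}(\cH_S)$. So the map from $H_c^{2N-q}(\cH^{\nf}_S)$ to this group is injective, and (iii) follows by duality.
\end{proof}

\section{The Tautological Ring}

We can now compare the upper bound of Proposition \ref{bound} with the cohomology.

\begin{theorem}\label{main}
For every $d\geq3$ there is a constant $C_d$ such that for $g\geq C_d(i+1)$ both maps
$$
\sR^i_{d,g}\longrightarrow R^i(\cH_{d,g})\longrightarrow W_{2i}H^{2i}(\cH^{\nf}_{d,g})
$$
are isomorphisms. The common dimension does not depend on $g$. It equals $\dim\Res(Z_d)^i_w$ for any $w\geq2i$.
\end{theorem}

\begin{proof}
By Proposition \ref{bound}, by (8) and by Theorem \ref{cohomology}(ii) we have three surjections
$$
\Res(Z_d)^i_b\to\sR^i_{d,g}\to R^i(\cH_{d,g})\to W_{2i}H^{2i}(\cH^{\nf}_{d,g}).
$$
By Theorem \ref{cohomology}(i) the first and the last space have the same finite dimension.
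\end{proof}

Put $e=\lfloor d/2\rfloor$. The next statement has the same shape as Faber's conjecture on the generators of $R^*(\mathcal M_g)$, with $d/2$ in the role of $g/3$.

\begin{corollary}\label{generators}
For all $g$ the ring $R^*(\cH_{d,g})$ is generated by $c,u_1,\dots,u_e$ and $\kappa_1,\dots,\kappa_{e-1}$. For $g\geq C_de$ these classes satisfy no relation in degree less than $e$.
\end{corollary}

\begin{proof}
Let $k>e$ and let $\mu$ consist of $k$ parts $2$. Then $\Phi_\mu\in I_d$, and by (7) it expresses $s_k$ in terms of $\theta,s_1,\dots,s_{k-1}$. So $\sR_{d,g}$ has the stated generators. If $|\mu|>d$ then $w(\mu)\geq|\mu|/2$ exceeds $e$, so all relations have degree at least $e$.
\end{proof}

\begin{corollary}\label{nil}
Let $\mathfrak n$ be the ideal $(c,u_1,\dots,u_e)$ of $\sR_{d,g}$. A power of $\mathfrak n$, with exponent depending only on $d$, vanishes, and
$$
\sR_{d,g}/\mathfrak n=\QQ[\kappa_1,\dots,\kappa_{e-1}] .
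$$
In particular $\kappa_1,\dots,\kappa_{e-1}$ satisfy no relation of degree $i$ on $\cH^{\nf}_{d,g}$ if $g\geq C_d(i+1)$. All $u_k$, and all $\kappa_k$ with $k\geq e$, lie in $\mathfrak n$.
\end{corollary}

\begin{proof}
Consider a complex point of the finitely generated algebra $\Res(A_d)$ at which $B^{(1)}\notin\{0,1,\dots,2d-2\}$. Suppose $c\neq0$. The two square roots $\pm h$ of $c$ give homomorphisms $A_d\to\CC$ with $\theta\mapsto\mp2h$. By Proposition \ref{basis} they are specializations of $\ev_\lambda$ and $\ev_{\lambda'}$ for two partitions of $d$. Evaluating on $B$ we find
$$
B^{(1)}=\sum(\lambda_i-1)+\sum(\lambda'_i-1),
$$
contrary to our assumption. So $c=0$. Then $a\mapsto a^{(0)}$ is a point of the finite graded algebra $A_d/\theta$, and all $u_k$ vanish. By the Nullstellensatz the ideal $(c,u_1,\dots,u_e)$ of $\Res(A_d)$ becomes nilpotent after inverting $\prod_{j=0}^{2d-2}(B^{(1)}-j)$. Since $b>2d-2$, this proves the first claim.

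Now map $\Lambda_d$ to $\QQ[\kappa_1,\dots,\kappa_{e-1}][h]/(h^2)$ by sending $\theta$ to $-2h$, sending $s_k$ to $\kappa_{k-1}h$ for $1\leq k\leq e$, and sending the higher $s_k$ to $0$. This kills all homogeneous elements of degree $>e$, hence it kills $I_d$. We obtain a surjection from $\sR_{d,g}$ onto the polynomial ring. It kills $c$, all $u_k$, and all $\kappa_k$ with $k\geq e$. As $\sR_{d,g}$ has the generators of Corollary \ref{generators}, its kernel is $\mathfrak n$.
\end{proof}

\begin{example}
Let $E$ be the Tschirnhausen bundle, the dual of $\gamma_*\mathcal O_{\cC}/\mathcal O_{\PP}$. By Grothendieck-Riemann-Roch
$$
1+{\rm ch}(E^\vee)=\frac{\exp(\theta)-1}{\theta}\ \gamma_*\Big(\frac{K}{\exp(K)-1}\Big).
$$
If $d-1$ divides $g$, then by \cite[Section 2]{GK} the Maroni divisor has class
$$
\mathfrak m=p_*\Big(c_2(E)-\frac{d-2}{2(d-1)}c_1^2(E)\Big)=\frac{g}{2(d-1)}\,B^{(0)}-\frac{\kappa_1}{12},
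$$
where $B^{(0)}=u_1$. So $\mathfrak m\equiv-\kappa_1/12$ modulo $\mathfrak n$. For $d\geq4$ it follows that $\mathfrak m^i\neq0$ whenever $g\geq C_d(i+1)$, whereas for $d=3$ we have $\mathfrak m^3=0$ by Section \ref{comparison}. Theorem \ref{main} also applies to the higher Maroni loci. Any component of codimension $i$ in this range, whether or not this is its expected codimension, has a tautological cohomology class on $\cH^{\nf}_{d,g}$.
\end{example}

\section{Covers That Factor}

If $d$ is prime, then $\cH^{\nf}_{d,g}=\cH_{d,g}$ and Theorem \ref{main} describes all algebraic cohomology classes of small degree. For composite $d$ there are further classes.

\begin{theorem}\label{factor}
Let $d$ be composite with least prime factor $l$, and put $i=2(l-1)(d/l-1)$. For large $g$ the locus $F\subset\cH_{d,g}$ of covers that factor has codimension $i$. The class of each of its components of codimension $i$ is non-tautological, both in the Chow ring and in cohomology.
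\end{theorem}

\begin{proof}
Consider composites $C\to C'\to\PP^1$ of degrees $n$ and $d/n$, with $C'$ of genus $g'$. The general one has
$$
\big(2g-2-n(2g'-2)\big)+\big(2g'-2+2d/n\big)
$$
branch points. So these covers form a locus of codimension $2(n-1)(d/n-1+g')$, and the minimum of this number is $i$.

By Theorem \ref{cohomology}(iii) in degree $2i-1$, the map $H^{2i}_F(\cH)\to H^{2i}(\cH)$ is injective. Its source has a basis consisting of the components of $F$ of codimension $i$. Thus the class of such a component is non-zero, and it restricts to zero on $\cH^{\nf}$. By Theorem \ref{main} no tautological class has both properties.
\end{proof}

For $d=4$ this says that the composites $C\to\PP^1\to\PP^1$ of two double covers give a non-tautological class of codimension $2$.

\section{A Question}

The construction that produced $\sM$ from $Z_d$ can be applied to a Tate resolution of $A_d$ over $\QQ[\theta]$. After putting $s_1^{(1)}=2g-2$ we obtain a differential graded algebra $\sM_{d,g}$ with $H_0(\sM_{d,g})=\sR_{d,g}$. Theorems \ref{cohomology} and \ref{main} suggest the following.

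\begin{question}
Is the whole cohomology ring of $\cH^{\nf}_{d,g}$ isomorphic in a stable range to the homology of $\sM_{d,g}$? Is $\CH^i(\cH^{\nf}_{d,g})=R^i(\cH_{d,g})$ for $g$ large with respect to $i$?
\end{question}

For $d\leq5$ the second question has a positive answer by \cite{CL1,CL2}. By Theorem \ref{main} it is in general equivalent to the injectivity of the cycle class map on $\cH^{\nf}_{d,g}$.

\section{Comparison with the Results of Canning--Larson and Bianchi}\label{comparison}

We write $B_j=B+j\theta$. With $x=B^{(0)}$ we then have $B_j=x+b_jh$, where $b_j=b-2j$.

For $d=3$ we have $A_3=\QQ[\theta,B]/(B_0B_1B_2)$. The coefficient of $h$ in this relation expresses $c$ as a multiple of $x^2$, and the other coefficient then gives $x^3=0$. So $\sR_{3,g}=\QQ[x]/(x^3)$. By \cite[Theorem 1.1]{CL2} this is the Chow ring of $\cH_{3,g}$ for $g\geq6$, while for $g\leq5$ there are further relations. Some lower bound on $g$ in Theorem \ref{main} is therefore necessary.

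For $d=4$ and $d=5$, after subtracting from $z_3$ a multiple of $\xi^2$, one finds
$$
Z_4=\QQ[\xi,z]/(\xi z,\ z^2,\ \xi^4),\qquad Z_5=\QQ[\xi,z]/(\xi^2z,\ z^2,\ \xi^5).
$$
In codimensions $1,2,3,4$ Theorem \ref{main} then gives the dimensions $2,4,3,2$ and $2,5,6,7$ respectively. These agree with \cite[Theorem 1.1]{CL2}.

We finish by looking at the multiplication for $d=4$. Put $Y=4\Phi_{(3)}-B_0B_1$. By Lemma \ref{eval} the pair $(-B/\theta,\,Y/\theta^2)$ takes the following values.
$$
\begin{array}{c|ccccc}
\lambda&(1,1,1,1)&(2,1,1)&(2,2)&(3,1)&(4)\\ \hline
&(0,0)&(1,0)&(2,-2)&(2,\tfrac23)&(3,0)
\end{array}
$$
Hence $I_4$ contains
$$
B_2Y,\qquad B_0B_1B_2B_3,\qquad 3Y^2+4\theta^2Y-2\theta B_0B_1B_3 . \eqno(19)
$$
The coefficient of $h$ in the first relation says that $Y=y(x-b_2h)$ for a class $y$ of degree $1$. So $\sR_{4,g}$ is generated by $x$, $y$ and $c$. The other coefficient of the first relation, and the coefficient of $h$ in the second, give
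$$
4(g+1)^2\,yc=x^2y,\qquad 4(g^2+3g+1)\,xc=-x^3 . \eqno(20)
$$
Using these, the coefficient of $h$ in the third relation becomes a non-zero multiple of
$$
Q=x(y^2+\alpha xy+\beta x^2),\qquad \alpha=\frac{2}{3(g+1)^2},\quad\beta=\frac{2g+5}{3(g^2+3g+1)} .
$$
From (20) we also get $x^3y=0$. The remaining coefficient of the second relation in (19) expresses $c^2$ as a multiple of $x^4$. So the parts of degree $3$ and $4$ of $\sR_{4,g}$ are spanned by forms in $x$ and $y$. For large $g$ they have dimensions $3$ and $2$. Hence the relations between $x$ and $y$ are spanned by $Q$ in degree $3$, and by $xQ$, $yQ$ and $x^3y$ in degree $4$.

\begin{theorem}\label{unstable}
For large $g$ the graded rings $H^*(\cH_{4,g})/H^{>8}$ are pairwise non-isomorphic. The same holds for $\cH^{\nf}_{4,g}$, and for the tautological rings truncated in codimension $4$.
\end{theorem}

\begin{proof}
The relations of $Z_4$ have order at least $3$, so $H^2(\cH^{\nf}_{4,g})$ is pure by Theorem \ref{cohomology}(i). It equals $H^2(\cH_{4,g})$, because the covers that factor have codimension $2$. By Theorem \ref{main} this space has basis $x,y$, and the relations of degree $3$ and $4$ between $x$ and $y$ in cohomology are the ones just found.

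An isomorphism of graded rings must respect these relations. The greatest common divisor of the quartic relations is $x$, and the quartic relations divisible by $x^3$ are the multiples of $x^3y$. So the ring determines $x$ and $y$ up to scalars. It therefore determines the number
$$
\frac{\alpha^2}{\beta}=\frac{4(g^2+3g+1)}{3(2g+5)(g+1)^4},
$$
which is a strictly decreasing function of $g$.
\end{proof}

Thus the question in \cite[Remark 1.8]{Bi2}, whether the ring structure stabilizes together with the Betti numbers, has a negative answer already for $d=4$.

\begin{thebibliography}{99}

\bibitem{Bi1} A. Bianchi, \emph{Deloopings of Hurwitz spaces}. Compositio Math. 160 (2024).

\bibitem{Bi2} A. Bianchi, \emph{Stable rational cohomology splitting of moduli of branched covers of curves}. arXiv:2609.36884.

\bibitem{CL1} S. Canning, H. Larson, \emph{Tautological classes on low-degree Hurwitz spaces}. arXiv:2103.09902.

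\bibitem{CL2} S. Canning, H. Larson, \emph{Chow rings of low-degree Hurwitz spaces}. J. Reine Angew. Math. 789 (2022); arXiv:2110.01059.

\bibitem{DP} R. Das, D. Petersen, \emph{The Mumford conjecture (after Bianchi)}. Preprint, 2024.

\bibitem{FH} H. K. Farahat, G. Higman, \emph{The centres of symmetric group rings}. Proc. Roy. Soc. London Ser. A 250 (1959), 212--221.

\bibitem{GK} G. van der Geer, A. Kouvidakis, \emph{The cycle classes of divisorial Maroni loci}. Int. Math. Res. Not. (2017).

\bibitem{GJ} I. P. Goulden, D. M. Jackson, \emph{The combinatorial relationship between trees, cacti and certain connection coefficients for the symmetric group}. European J. Combin. 13 (1992), 357--365.

\bibitem{Ho} Q. P. Ho, \emph{Homological stability and densities of generalized configuration spaces}. Geom. Topol. 25 (2021).

\bibitem{KL} M. E. Kazarian, S. K. Lando, \emph{Towards the intersection theory on Hurwitz spaces}. Izv. Math. 68 (2004); arXiv:math/0410388.

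\bibitem{Kl} P. Kluitmann, \emph{Hurwitz action and finite quotients of braid groups}. In: Braids, Contemp. Math. 78 (1988), 299--325.

\bibitem{LL1} A. Landesman, I. Levy, \emph{Homological stability for Hurwitz spaces and applications}. arXiv:2503.03861.

\bibitem{LL2} A. Landesman, I. Levy, \emph{The stable homology of Hurwitz modules and applications}. arXiv:2510.02068.

\bibitem{LS} M. Lehn, C. Sorger, \emph{Symmetric groups and the cup product on the cohomology of Hilbert schemes}. Duke Math. J. 110 (2001), 345--357.

\bibitem{PV} A. Patel, R. Vakil, \emph{On the Chow ring of the Hurwitz space of degree three covers of $\PP^1$}. arXiv:1505.04323.

\bibitem{Sa} M. Saito, \emph{Mixed Hodge modules}. Publ. Res. Inst. Math. Sci. 26 (1990), 221--333.

\bibitem{Sn} P. \'Sniady, \emph{Gaussian fluctuations of characters of symmetric groups and of Young diagrams}. Probab. Theory Related Fields 136 (2006), 263--297.

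\bibitem{Zh} A. Zheng, \emph{Stable cohomology of the moduli space of trigonal curves}. arXiv:2106.07245.

\end{thebibliography}

\end{document}
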